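# Long Cycles in Vertex-Transitive Graphs with Polylogarithmic Loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lovász asked whether every connected vertex-transitive graph has a Hamiltonian path. We show that every such graph on $n\ge3$ vertices has a cycle of length $\Omega(n/\log^{122}n)$. This follows from a statement that uses no symmetry: in a graph of bounded degree, a set $W$ whose edge-connectivity is polylogarithmic forces a cycle of length $|W|/\mathrm{polylog}\,n$. The main tool is a forest grown behind a well-linked boundary, which Raymond and Thilikos used to force planar minors.

## 1 Introduction

The length of a longest cycle is one of the oldest graph invariants, and one of the hardest to bound from below. Local conditions say little about it: some 3-connected cubic graphs on $n$ vertices have no cycle longer than $O(n^{0.95})$ [6]. Symmetric graphs are expected to behave differently. Formally, a graph is *vertex-transitive* if any vertex can be mapped to any other by an automorphism.

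**The Lovász conjecture.** In 1969, Lovász [23] asked whether every connected vertex-transitive graph has a Hamiltonian path. This is known for large dense graphs [10]. In general, Babai [2] found a cycle of length $\sqrt{3n}$. The exponent was raised to $3/5$ by DeVos [12], to $13/21$ by Groenland, Longbrake, Steiner, Turcotte and Yepremyan [16], and to $9/14$ by Norin, Steiner, Thomassé and Wollan [24].

Two recent preprints give $n^{2/3-o(1)}$ (Bucić, Christoph, Pokrovskiy and Steiner [7]) and $n^{1-o(1)}$ (Li and Methuku [22]), the latter through a structure theorem for vertex-transitive graphs. We quote these two bounds from memory, and no proof below depends on them. We know of no earlier bound that loses only a power of $\log n$.

**Forests behind a linked boundary.** Leaf and Seymour [21], extending an argument of Diestel [14], showed that a graph of large treewidth has a separation with any prescribed forest modelled on one side and a boundary that is linked in the other. Raymond and Thilikos [25] turned this into a method for forcing planar patterns at low cost. One chooses the forest so that many branch sets touch the boundary, and completes the pattern with paths on the far side.

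We follow this plan, with a forest rooted at prescribed vertices and with a single cycle as the pattern. It shows that a well-connected region can reconnect many passages of a closed trail without using a vertex twice. We then run an Euler tour through many such regions.

**Our results.** We find a cycle whose length is within a polylogarithmic factor of

- the size of any sufficiently edge-linked set, in graphs of small degree;
- the number of vertices, in graphs of small degree with a weak isoperimetric inequality;
- the number of vertices, in all connected vertex-transitive graphs.

The precise statements are in Section 3. We do not obtain a Hamiltonian path, or a cycle of linear length.

## 2 Definitions

Graphs are finite and loopless. They may have parallel edges, except for the vertex-transitive ones. Logarithms are in base 2. In Sections 2–7, $G$ has vertex set $V$, $n\ge2$ vertices and maximum degree at most $\Delta$. We set
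$$\lambda=\lceil\log(\Delta n)\rceil,\qquad \alpha=\frac1{10\lambda},$$
so $G$ has fewer than $2^\lambda$ edges. We write $e(A,A')$ for the number of edges between disjoint sets $A$ and $A'$, $\delta(A)$ for the set of edges leaving $A$, and $d(A)=|\delta(A)|$.

**Definition 1** (edge-linked set). A set $W\subseteq V$ is *$k$-edge-linked* if $d(A)\ge\min\{k,|W\cap A|,|W\setminus A|\}$ for every $A\subseteq V$.

This is an edge version of the highly connected sets of [15].

**Definition 2** (light set, cluster). Given $X\subseteq V$ and $Y\subseteq X$, let $b(Y)=e(Y,V\setminus X)$. We call $Y$ *light* in $X$ if $b(Y)\le d(X)/2$. A nonempty set $X$ is a *cluster* if $G[X]$ is connected and $e(Y,X\setminus Y)\ge\alpha\,b(Y)$ for every light $Y$.

**Definition 3** (free set). Let $X$ be a cluster. For $A\subseteq X$, let $\partial A$ be the set of vertices of $A$ with a neighbour in $X\setminus A$, and let $\beta(A)=|\partial A|$. A set $Z\subseteq X$ is *free* if $|Z\cap A|\le\beta(A)$ for every light $A$. We set $\theta(X)=\alpha\,d(X)/(2\Delta)$.

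The function $\beta$ is submodular. Suppose that $d(X)>0$. Then $X$ is not light, so every nonempty light set has $\beta\ge1$ and every single vertex is free. If $\theta(X)\ge1$, every single vertex is light. A light set $A$ satisfies $b(A)\le\Delta\beta(A)/\alpha$, and therefore

$$\text{a union of light sets whose }\beta\text{-values sum to at most }\theta(X)\text{ is light.}\tag{1}$$

**Definition 4** (routable cluster). Let $X$ be a cluster, $Z\subseteq X$, and let $M$ be a set of disjoint pairs from $Z$, viewed as new edges. A cycle of $G[X]+M$ *closes* $(Z,M)$ if it contains $M$ and avoids the vertices of $Z$ not covered by $M$. We call $X$ *$\kappa$-routable* if such a cycle exists whenever $Z$ is free, $\kappa(|Z|-2)<d(X)$ and $M\neq\emptyset$. We refer to $\kappa$ as the *cost*.

## 3 Results

Section 4 contains the forest lemma and other tools. Section 5 bounds the cost of a cluster by roughly the square root of its boundary. Section 6 gives a polylogarithmic cost for clusters that are minimal among those with large boundary. Theorems 1 and 2 are proved in Section 7, and Theorem 3 in Section 8. Below, $c$ is an absolute integer constant and $k=c\Delta^4\lambda^{13}$.

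**Theorem 1.** *If $G$ has a $k$-edge-linked set $W$ with $|W|\ge3k$, then $G$ has a cycle of length at least $|W|/(c\Delta^4\lambda^{10})$.*

**Theorem 2.** *Let $s$ be a positive integer with $n\ge6\Delta sk$. If $G$ is connected and $d(A)\ge k$ whenever $s\le|A|\le n/2$, then $G$ has a cycle of length at least $n/(2cs\Delta^5\lambda^{10})$.*

**Theorem 3.** *Every connected vertex-transitive graph on $n\ge3$ vertices has a cycle of length $\Omega(n/\log^{122}n)$.*

For example, fix $\Delta$ and $\varepsilon>0$. By Theorem 2, if $d(A)\ge|A|^\varepsilon$ for all $|A|\le n/2$, then $G$ has a cycle of length $n/\mathrm{polylog}\,n$.

## 4 Preliminaries

Apart from Menger's theorem, we use two published results, both in Section 8.

**Proposition 1** (Karger [19]). *There is a constant $c_0$ such that the following holds for large $n$. Keep the edges of an $n$-vertex graph independently, each with its own probability. If every cut has expected size at least $c_0\log n$, then with positive probability every cut has between half and twice its expected size.*

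**Proposition 2** (Watkins [26]; Bondy and Locke [5]). *A connected vertex-transitive graph of degree at least 3 is 3-connected. A 3-connected graph with a path of length $p$ has a cycle of length at least $2p/5$.*

For a large absolute integer $a$, we fix
$$\ell=640\lambda^2+1,\qquad L=2\ell+2,\qquad w=a^2\Delta^4\lambda^{13},$$
$$\kappa_0=35a\Delta^3\lambda^7,\qquad K=61L\kappa_0,\qquad \kappa_1=30\Delta K/\alpha .$$
Then $\kappa_1=O(a\Delta^4\lambda^{10})$, so we can choose $a$ such that
$$\kappa_0\ge6\Delta^2/\alpha,\qquad \kappa_0^2\ge108\Delta^2w/\alpha,\qquad \alpha w>384L\kappa_1.\tag{2}$$
A cluster $X$ is *big* if $d(X)\ge w$, and *small* otherwise. It is *solid* if it is big and no proper subset of it is a big cluster.

The first lemma is the usual well-linked decomposition (see [8, 9]).

**Lemma 1.** *A nonempty set $X$ that is not a cluster splits into two nonempty sets, each with $d$-value at most $d(X)$. Every $A\subseteq V$ has a partition into clusters whose $d$-values sum to at most $2d(A)$.*

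*Proof.* Let $g(x)=x(1+\lambda^{-1}\log x)$ and $g(0)=0$, so $x\le g(x)\le2x$ for integers $x\le2^\lambda$. It suffices to find a split as in the first claim that does not increase the sum of the values $g(d(\cdot))$.

If $G[X]$ is disconnected, split off a component. Otherwise take a light $Y$ with $f:=e(Y,X\setminus Y)<\alpha b(Y)$. Then $d(Y)=b(Y)+f\le\frac34d(X)$ and $d(X\setminus Y)=d(X)-b(Y)+f\le d(X)$. The sum increases by at most $4f-\lambda^{-1}b(Y)\log\frac43$, which is negative. ∎

**Lemma 2.** *Let $X$ be a cluster and let $\emptyset\ne T\subseteq X$ satisfy $3\Delta|T|\le\theta(X)$. There is a light set $R\supseteq T$ with $b(R)\le\Delta^2|T|/\alpha$ such that:*

1. *if $Z\subseteq T$ and $Z'\subseteq X\setminus R$ are free and $|Z'|\le2$, then $Z\cup Z'$ is free;*
2. *if $P$ is light and $\partial P=\{y\}\subseteq R$, then $P\subseteq R$.*

*Proof.* All unions below are light by (1). Among the light supersets of $T$ with minimum $\beta$, let $A$ be maximal. Obtain $R$ in the same way from the set consisting of $A$ and its neighbours in $X$. Then $\beta(A)\le|T|$ and $\beta(R)\le\Delta|T|$, which gives the bound on $b(R)$. In (ii) we have $\beta(R\cup P)\le\beta(R)$, so $P\subseteq R$.

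Suppose that a light set $C$ violates (i). After shrinking $Z$ and $Z'$, we have $Z\cup Z'\subseteq C$, $Z'\neq\emptyset$ and $\beta(C)<|Z|+|Z'|$. Since $C\not\subseteq R$, we have $\beta(C\cup R)>\beta(R)$. Submodularity gives $\beta(C\cap R)\le\beta(C)-1\le|Z|$.

As $\beta(C\cap A)\ge|Z|$, submodularity now gives $\beta((C\cap R)\cup A)\le\beta(A)$, so $C\cap R\subseteq A$. Thus $C$ is the union of $C\cap A$ and $C\setminus R$, and no edge joins these two sets. Hence $\beta(C)=\beta(C\cap A)+\beta(C\setminus R)\ge|Z|+|Z'|$, a contradiction. ∎

Next is the rooted form of the forest lemma of [21] that replaces the one used in [25].

**Lemma 3.** *Let $X$ be a cluster, $Z\ne\emptyset$ a free set, and $q\ge1$ an integer with $3q|Z|\le\theta(X)$. There are a set $B\subsetneq X$ and disjoint connected sets $T_z\subseteq X\setminus B$, with $z\in T_z$ for $z\in Z$, such that:*

1. *$e(T_z,B)\ge q$ for every $z\in Z$;*
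2. *$e(Y,X\setminus B)\le e(Y,B\setminus Y)$ for every light $Y\subseteq B$.*

*Proof.* Call a light set $A$ *anchored* if $\beta(A')\ge\beta(A)$ for every light $A'\supseteq A$. For such $A$ and $A'$, the graph $G[A']$ has $\beta(A)$ disjoint paths from $\partial A$ to $\partial A'$. Indeed, suppose that a smaller set $D$ separates them. The union of $A$, $D$ and the vertices reachable from $\partial A\setminus D$ in $G[A']-D$ is then a light superset of $A$ whose boundary lies in $D$, which is impossible. Each of the paths meets $A$ only in its first vertex.

Consider anchored sets $A$ with disjoint connected subsets $T_z\ni z$ that cover $\partial A$, each containing between 1 and $q$ of its vertices. The set $A=Z$ is one example. Choose $A$ maximal.

Every light $A'\supsetneq A$ has $\beta(A')>\beta(A)$. Otherwise $A'$ is anchored, and extending the sets $T_z$ along the paths above contradicts maximality.

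Suppose that some $T_z$ has fewer than $q$ vertices of $\partial A$, and let $v\in X\setminus A$ be a neighbour of $T_z$. The set $A+v$ is light by (1). Hence $\partial(A+v)=\partial A+v$, and $A+v$ is anchored. Adding $v$ to $T_z$ contradicts maximality. So every $T_z$ has exactly $q$ vertices of $\partial A$.

Now choose a light $A^*\supseteq A$ that minimizes $e(A^*,X\setminus A^*)$, a number that is at most $\Delta q|Z|$. Put $B=X\setminus A^*$. Extending the sets $T_z$ along disjoint paths from $\partial A$ to $\partial A^*$ gives (i).

If a light $Y\subseteq B$ violated (ii), then $e(Y,X\setminus Y)\le2\Delta q|Z|$. So $b(A^*\cup Y)\le3\Delta q|Z|/\alpha\le d(X)/2$, and $A^*\cup Y$ would be a better choice than $A^*$. ∎

We call the sets $T_z$ *trees*. The last tool is Haxell's alternating tree argument [18], in a matroid form close to the theorem of Aharoni and Berger [1].

**Lemma 4.** *Let $\mathcal M$ be a matroid on a finite set $E$, let $\mathcal C\ni\emptyset$ be a family of subsets of $E$ closed under taking subsets, and let $r\ge0$ be an integer. Suppose that for every independent $J$ with $h:=r-|J|\ge1$ and every $T\subseteq E$ with $|T|\le2h$, there is an $x$ outside the span of $J$ such that $F+x\in\mathcal C$ for all $F\in\mathcal C$ with $F\subseteq T$. Then $\mathcal C$ contains an independent set of size $r$.*

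*Proof.* Suppose not. Consider sequences $(I;x_1,Y_1;\dots;x_t,Y_t)$, where $I$ is a largest independent member of $\mathcal C$ and the $Y_i$ are disjoint subsets of $I$, of which only the last may be empty. Write $I_i=I\setminus(Y_1\cup\dots\cup Y_i)$. We require:

- (a) $x_i$ is not spanned by $I_{i-1}$, for each $i$;
- (b) $(I\setminus\bigcup_{i\in N}Y_i)\cup\{x_i:i\in N\}\in\mathcal C$ for every $N\subseteq\{1,\dots,t\}$.

Choose a sequence for which $(|Y_1|,\dots,|Y_t|,\infty)$ is lexicographically least.

*Case 1: no $Y_i$ is empty.* Apply the hypothesis to $J=I_t$ and $T=\bigcup_iY_i\cup\{x_1,\dots,x_t\}$. Appending $(x,I_t)$ preserves (a) and (b) and gives a smaller sequence.

*Case 2: $Y_t=\emptyset$.* Then $I+x_t\in\mathcal C$, so $I$ spans $x_t$. Let $i$ be least such that $I_i$ does not span $x_t$. By (a), $1\le i<t$. There is a $y\in Y_i$, possibly $y=x_t$, such that $I_{i-1}-y+x_t$ is independent with the same span as $I_{i-1}$.

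Replace $I$ by $I-y+x_t$ and $Y_i$ by $Y_i-y$, and drop all pairs after the $i$-th. The spans of $I_0,\dots,I_{i-1}$ are unchanged, so (a) holds. The new set in (b) for $N$ is contained in the old set for $N+t$, so (b) holds. Again the sequence is smaller. ∎

## 5 Routing a cluster with a square-root bound on the cost

The next proof adapts Woodall's hopping lemma [27], as used by Häggkvist and Thomassen [17].

**Lemma 5.** *Let $M$ be a set of $m\ge1$ disjoint pairs of vertices of a graph $J$, covering a set $Z$. Suppose that any two vertices of $Z$ are joined by $3m$ internally disjoint paths with no inner vertex in $Z$. Then $J+M$ has a cycle containing $M$.*

*Proof.* The case $m=1$ is clear. Otherwise let $uv\in M$. By induction, there is a cycle $C$ that contains $M-uv$ and avoids $u$ and $v$. The $m-1$ paths of $C-M$ are its *segments*. Assume that the desired cycle does not exist.

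For a segment $\sigma$, the graph $J-(V(C)\setminus V(\sigma))$ has no two disjoint paths from $\{u,v\}$ to $\sigma$, since they would let us insert $uv$ into $C$. Choose one vertex meeting all such paths. Let $D$ consist of the chosen vertices that lie outside $V(C)\cup\{u,v\}$.

A *jump* is a path of $J-D$, possibly trivial, with no inner vertex in $V(C)\cup\{u,v\}$. Let $X_1$ and $Y$ be the sets of vertices of $C$ joined by a jump to $u$ and to $v$, respectively. By the choice of $D$, no segment contains distinct vertices $x\in X_1$ and $y\in Y$.

For $X\subseteq V(C)$, let $\mathrm{int}(X)$ be the set of vertices lying strictly between two vertices of $X$ on a segment. Obtain $X_{i+1}$ from $X_i$ by adding every vertex of $C$ that is joined to $\mathrm{int}(X_i)$ by a jump. Put $X_0=\emptyset$ and $X_\infty=\bigcup_iX_i$. Vertices of $X_i\setminus X_{i-1}$ have *level* $i$.

Since $|D|<3m$, there is a vertex $y\in Y$. Let $z\ne y$ be an end of its segment. The set $X_\infty\setminus\mathrm{int}(X_\infty)$ has at most $2(m-1)$ vertices, so some $u$–$z$ path has no inner vertex in this set, in $D$ or in $Z$. By induction along this path, all its vertices on $C$ belong to $X_\infty$, including $z$.

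So there is a least $p$ for which some segment contains distinct vertices $x\in X_p$ and $y\in Y$, and $p\ge2$. By minimality, $x$ has level $p$ and

$$\text{no segment with two vertices of }X_{p-1}\text{ meets }Y.\tag{3}$$

Delete from $C$ the part of this segment between $x$ and $y$, keeping its ends, and add a jump $Q$ from $v$ to $y$. This gives a path $R$ from $v$ to $x$. We repeatedly lower the level $i$ of the end $x$ while keeping three properties:

- $R$ contains $M-uv$;
- $R$ contains every subpath of a segment between two vertices of $X_{i-1}$;
- $R$ consists of parts of $C$, the jump $Q$, and jumps with an end of level greater than $i$.

Suppose that $i\ge2$, and take a jump $P$ from $x$ to some $x^*\in\mathrm{int}(X_{i-1})$. Then $x^*$ is an inner vertex of $R$. The jump $P$ shares no inner vertex with $Q$, as otherwise $x^*\in Y$, contrary to (3). It shares none with an earlier jump, as otherwise the high-level end of that jump would lie in $X_i$.

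Follow the segment of $x^*$ in the direction in which $R$ leaves $x^*$ towards $x$. Let $j\le i-1$ be least such that $X_j$ has a vertex strictly after $x^*$ in this direction, and let $x'$ be the first such vertex. It has level $j$, and the part of the segment from $x^*$ to $x'$ lies in $R$. None of the edges of this part lies between two vertices of $X_{j-1}$. Deleting this part, except for its ends, and adding $P$ gives a path from $v$ to $x'$ with the three properties.

Eventually the end $x$ has level 1. It lies on a segment with two vertices of $X_{p-1}$, so $x\notin Y$. As before, a jump from $x$ to $u$ has no inner vertex on $R$. Together with $R$ and $uv$ it forms the desired cycle, a contradiction. ∎

**Lemma 6.** *Every small cluster $X$ is $\kappa_0$-routable.*

*Proof.* Let $Z$ and $M$ be as in Definition 4, and put $j=|Z|$. If $j=2$, the connectivity of $G[X]$ suffices. Otherwise $j<3d(X)/\kappa_0$, and (2) gives $6\Delta j^2\le\theta(X)$. Apply Lemma 3 with $q=2\Delta j$.

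Suppose that $D\subseteq B$ meets all paths through $B$ between two trees $T_z$ and $T_{z'}$. The subsets of $B\setminus D$ reachable from the two trees are disjoint, so one of them is light, say the set $Y$ reachable from $T_z$. By Lemma 3,
$$q\le e(T_z,D)+e(T_z,Y)\le e(T_z,D)+e(Y,D)\le\Delta|D|.$$
Hence $|D|\ge2j\ge3|M|$.

Add to $G[B]$ one vertex for each tree whose root is covered by $M$, with the edges from that tree to $B$. By Menger's theorem, Lemma 5 applies to this graph. Expanding the added vertices into paths in their trees gives a cycle closing $(Z,M)$. ∎

## 6 Routing a solid cluster with a polylogarithmic bound on the cost

### 6.1 Routes in a partition

Let $B\subseteq V$ be partitioned into clusters, called *parts*. Let $H$ be the graph obtained from $G[B]$ by contracting every part and deleting loops. Fix $\kappa\ge\kappa_0$.

**Definition 5** (route, token). A *route* is a path of $H$, possibly extended at each end by an edge of $\delta(B)$, with between 1 and $L$ edges in total. At each part $X$ that it visits, it has one or two edges of $\delta(X)$. Their ends in $X$ are the *entries* of the visit.

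If there is one edge, or if the two entries are distinct and form a free set, the *tokens* of the visit are its entries. Otherwise the visit is *local*, and we fix a *pocket* $P$ and one token as follows.

- If the entries coincide, this vertex is both the pocket and the token.
- If they differ, $P$ is a light set containing both with $\partial P=\{y\}$, and $y$ is the token.

The tokens of a single visit form a free set. A pocket is connected, since in the second case each of its components meets $\partial P$.

**Definition 6** (feasible family). A family of edge-disjoint routes is *feasible* if, in each part $X$, the tokens of its visits are distinct and form a free set $Z$ with $\kappa(|Z|-2)<d(X)$.

Subfamilies of feasible families are feasible.

**Lemma 7.** *For every family $\mathcal T$ of routes there is a set $\Phi$ of at most $3\kappa L|\mathcal T|$ edges such that any route avoiding $\Phi$ can be added to any feasible subfamily of $\mathcal T$, keeping it feasible.*

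*Proof.* Put the edges of $\mathcal T$ in $\Phi$. Consider a part $X$ in which $\mathcal T$ has a nonempty set $T$ of tokens. If $\kappa|T|\ge d(X)$, add $\delta(X)$ to $\Phi$. Otherwise Lemma 2 applies by (2), and we add the edges of $\delta(X)$ with an end in its set $R$. In both cases we add at most $\kappa|T|$ edges. A route has at most $2L$ tokens, so the bound on $|\Phi|$ follows.

A route avoiding $\Phi$ can visit such a part only in the second case, and then its entries lie outside $R$. So do its tokens, by Lemma 2(ii). Lemma 2(i) shows that the enlarged token set is free. Its size is at most $|T|+2$, and $\kappa|T|<d(X)$. ∎

The next argument resembles Kotzig's changes of transitions in Euler tours [20].

**Lemma 8.** *Suppose that every part is $\kappa$-routable. With the parts contracted, let $Q$ be a closed trail that traverses each route of a feasible family from end to end, and otherwise stays outside $B$. Then the edges of $Q$, together with paths inside the parts, form a closed trail that passes through each vertex of $B$ at most once. In a part where some route ends, these paths include those of a closing cycle, which may be chosen freely.*

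The structure of the graph outside $B$ plays no role here, so we may contract sets or add edges there.

*Proof.* We expand the parts one at a time. Consider a part $X$ with token set $Z$. Since the tokens are distinct and $Z$ is free, a pocket contains no token but its own. A connected set can enter a pocket only through its token, so the pockets are disjoint. Join the entries of each local visit inside its pocket.

If $Q$ has other passages through $X$, they cut it into subtrails whose ends are distinct tokens. These subtrails define a set $M$ of disjoint pairs. Take a cycle closing $(Z,M)$. Its paths in $G[X]$ end outside the pockets and avoid their tokens, so they avoid the pockets. Replace each edge of $M$ by its subtrail. The result is one closed trail, and its passages through the other parts are unchanged up to direction. ∎

We also need to find routes that avoid $\Phi$. For $A\subseteq B$, write $e_B(A)=e(A,B\setminus A)$. Call a family $\mathcal N$ of parts *sparse* if, for every subfamily with union $A$, the $d$-values of its members sum to at most $2d(A)$. By Lemma 1, a partition of any set into clusters that minimizes the sum of the $d$-values is sparse.

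**Lemma 9.** *Let $\mathcal N$ be sparse, let $\Phi$ be a set of edges, and let $U_1,\dots,U_p$ be unions of parts. Let $U_i^+$ be the union of the parts at distance at most $\ell$ from $U_i$ in $H-\Phi$. Suppose that $U_i^+\setminus U_i$ is a union of members of $\mathcal N$, and that $d(A)\le4e_B(A)/\alpha$ for all $A\subseteq U_i^+$. Then there are disjoint sets $A_i\subseteq U_i^+$ that together cover $\bigcup_iU_i$ and satisfy $\sum_ie_B(A_i)\le4|\Phi|$.*

*Proof.* We choose the sets $A_i$ in order. Let $H_i$ be $H-\Phi$ with the parts in $A_1,\dots,A_{i-1}$ deleted. Let $D_r$ be the union of the parts at distance at most $r$ in $H_i$ from what remains of $U_i$. Let $s_r$ be the number of edges of $H_i$ leaving $D_r$. We claim that $s_r\le e_B(D_r)/4$ for some $r<\ell$.

Otherwise $s_r\ge1$ and $d(D_r)\le16s_r/\alpha$ for all $r<\ell$. Put $\gamma=32/\alpha$. For $r<r'<\ell$, sparseness gives
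$$s_r+\dots+s_{r'-1}\le2d(D_{r'}\setminus D_r)\le\gamma(s_r+s_{r'}).$$
Let $\mu=\gamma\lambda=(\ell-1)/2$ and $\sigma_t=s_{\mu-t}+\dots+s_{\mu+t}$. Then $\sigma_t\le\gamma(\sigma_{t+1}-\sigma_t)$ for $t<\mu$. So $\sigma_\mu\ge(1+1/\gamma)^{\gamma\lambda}\ge2^\lambda$, which exceeds the number of edges. This proves the claim, and we set $A_i=D_r$ for such an $r$.

Let $F$ be the set of edges of $H$ leaving some $A_i$. An edge of $F\setminus\Phi$ is counted by $s_r$ for the first $A_i$ that it leaves. Hence $|F|\le|\Phi|+\frac14\sum_ie_B(A_i)$. Since $\sum_ie_B(A_i)\le2|F|$, the lemma follows. ∎

### 6.2 Closing the forest

**Lemma 10.** *Let $S$ be solid, let $Z\subseteq S$ be free with $\kappa_1(|Z|-2)<d(S)$, and let $M$ be a possibly empty set of disjoint pairs from $Z$. Then some cycle with at least $d(S)/\kappa_1$ vertices closes $(Z,M)$. In particular, $S$ is $\kappa_1$-routable.*

*Proof.* By (2), $d(S)>\kappa_1$. Using Lemma 2 repeatedly, add $\lceil d(S)/\kappa_1\rceil\ge2$ *extra* vertices to $Z$, keeping it free. This is possible because the final size is at most $5d(S)/\kappa_1=\theta(S)/(3K)$ and $K\ge\Delta$. Apply Lemma 3 to the enlarged set with $q=K$.

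The set $B$ is a proper subset of $S$, so it contains no big cluster. Take a sparse partition of $B$ into clusters. By Lemma 6, all parts are $\kappa_0$-routable, and we use Section 6.1 with $\kappa=\kappa_0$. For a light $Y\subseteq B$, Lemma 3(ii) gives $e(Y,S\setminus Y)\le2e_B(Y)$, and hence
$$d(Y)\le(2+2/\alpha)\,e_B(Y)\le4e_B(Y)/\alpha.\tag{4}$$

Arrange cyclically the trees of the extra vertices and of the vertices covered by $M$, so that each pair of $M$ is consecutive. The remaining positions between consecutive trees are *gaps*. We want a feasible family with one route for each gap, joining its two trees.

Apply Lemma 4. The elements are the pairs consisting of a gap and a route for it, the matroid allows one element per gap, and $\mathcal C$ consists of the feasible families. Suppose that $h$ gaps are unfilled and that $|\mathcal T|\le2h$. Lemma 7 gives a set $\Phi$ with $|\Phi|\le6\kappa_0Lh$. We must fill one of these gaps with a route avoiding $\Phi$.

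For a tree $T$, let $U_T$ be the union of the parts joined to $T$ by an edge outside $\Phi$. Call $T$ *bad* if $U_T^+$ is light in $S$. Two sets that are not light intersect. So if neither tree of a gap is bad, the trees are joined by a route with at most $2\ell+2=L$ edges that avoids $\Phi$.

We may thus assume that every unfilled gap has a bad tree, so that at least $h/2$ trees are bad. By (4), Lemma 9 applies to their sets $U_T$. Each edge from a bad tree to $B$ lies in $\Phi$ or ends in some $A_i$. By Lemma 3,
$$Kh/2\le|\Phi|+\sum_ie_B(A_i)\le5|\Phi|\le30\kappa_0Lh.$$
This contradicts $K=61L\kappa_0$, so Lemma 4 provides the family.

With the trees and parts contracted, the routes and $M$ form a closed trail that passes once through each tree of the arrangement. Apply Lemma 8, and expand each of these trees into a path. The resulting cycle closes $(Z,M)$ and meets the tree of every extra vertex. ∎

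## 7 Finding a long cycle from an edge-linked set

We take $c$ so large that $k\ge2w$ and $c\Delta^4\lambda^{10}\ge5\kappa_1$. Let $W$ be as in Theorem 1, and put $k'=2w$. Then $W$ is $k'$-edge-linked and $|W|\ge3k'$. Delete edges until $G$ is edge-minimal with $W$ still $k'$-edge-linked; clusters refer to this graph. Write $\tau(A)=|W\cap A|$.

The next lemma is a variant of the deletable edge argument of Chekuri and Chuzhoy [8].

**Lemma 11.** *If $\tau(A)\le|W|/2$ and $A$ contains a big cluster $S$, then $d(A)\ge\alpha w/8$.*

*Proof.* Suppose that $j:=d(A)<\alpha w/8$. Then $\tau(A)\le j$ and $d(S)>8j/\alpha$. Put $\rho(Y)=\min\{k',\tau(Y),\tau(V\setminus Y)\}$, and call $Y$ *tight* if $d(Y)=\rho(Y)$. By minimality, every edge leaves some tight set. Removing a set $D$ from $Y$ lowers $\rho(Y)$ by at most $\tau(Y\cap D)$.

Among the sets $D\subseteq A$ for which $D\cap S$ is not light in $S$, minimize $d(D)+\tau(D)$, and then $|D|$. Comparing with $A$ gives $d(D)\le2j$. Thus $b(S\setminus D)\le2j/\alpha$, where $b$ refers to $S$.

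Let $Y$ be tight. Since $d(Y\setminus A)\ge\rho(Y)-j$, at most $2j$ edges of $\delta(Y)$ have both ends in $A$. Replacing $Y$ by its complement if needed, we get $b(Y\cap S)\le2j/\alpha$. Hence $(D\setminus Y)\cap S$ is not light.

If $Y$ met $D$, the choice of $D$ would give $d(D\setminus Y)>d(D)+\tau(Y\cap D)$. The inequality $d(Y\setminus D)+d(D\setminus Y)\le d(Y)+d(D)$ would then yield
$$d(Y\setminus D)<d(Y)-\tau(Y\cap D)\le\rho(Y\setminus D),$$
which is impossible. So no tight set splits $D$, and $G[D]$ has no edges.

More than half of the edges of $\delta(S)$ have an end in $D\cap S$, and these all leave $D$. Hence $d(S)<4j$, a contradiction. ∎

**Lemma 12.** *If $A$ contains no big cluster, then $\tau(A)\le2d(A)$.*

*Proof.* Call a set $N$ *large* if $d(N)<k'$ and $\tau(N)\ge k'$. A large set misses fewer than $k'$ vertices of $W$, so it contains more than $2k'$ of them.

Suppose that $A$ has a large subset, and take a minimal one, $N$. If $d(N)<w$, deleting any vertex leaves a large set. Otherwise $N$ is not a cluster, and one of the two sets given by Lemma 1 is large. Both are contradictions.

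Every cluster $N\subseteq A$ is therefore small and not large, so $\tau(N)\le d(N)$. Now apply Lemma 1. ∎

*Proof of Theorem 1.* Let $\mathcal S$ be a maximal family of disjoint solid clusters. The set $R$ of remaining vertices contains no big cluster. Let $\mathcal N$ be a sparse partition of $R$ into clusters.

For $S\in\mathcal S$, Lemma 12 applied to $S$ minus a vertex gives $\tau(S)\le1+2(d(S)+\Delta)\le3d(S)$. It also gives $\tau(R)\le2d(R)\le2\sum_{S}d(S)$. Hence
$$\sum_{S\in\mathcal S}d(S)\ge|W|/5.\tag{5}$$
If $|\mathcal S|=1$, Lemma 10 with $Z=\emptyset$ finishes the proof. Assume that $|\mathcal S|\ge2$.

Use Section 6.1 with $B=V$, the partition $\mathcal S\cup\mathcal N$ and $\kappa=\kappa_1$. All parts are $\kappa_1$-routable by Lemmas 6 and 10. A *hop* is a route between two members of $\mathcal S$ whose inner parts lie in $\mathcal N$. We view it as an edge on the vertex set $\mathcal S$.

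We claim that some feasible family consists of two disjoint spanning trees of hops. Apply Lemma 4 to the direct sum of two copies of the graphic matroid of the hops, with $r=2(|\mathcal S|-1)$. Suppose that two forests together lack $h$ edges and that $|\mathcal T|\le2h$. Lemma 7 gives a set $\Phi$ with $|\Phi|\le6\kappa_1Lh$. One of the forests has $p\ge h/2+1$ components. Let $U_1,\dots,U_p$ be the unions of their clusters.

Suppose that no hop avoiding $\Phi$ joins two of these components. The sets $U_i$ are then at pairwise distance more than $2\ell$ in $H-\Phi$. So the sets $U_i^+$ are disjoint, and each $U_i^+\setminus U_i$ is a union of members of $\mathcal N$. At most one $U_i^+$ contains more than half of $W$.

Apply Lemma 9 to the others, noting that $e_B=d$ here. By disjointness $A_i\supseteq U_i$, so Lemma 11 gives
$$\frac h2\cdot\frac{\alpha w}8\le\sum_id(A_i)\le4|\Phi|\le24\kappa_1Lh.$$
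This contradicts (2), and the claim follows.

Keep the first tree, and add the subforest of the second that makes all degrees even. An Euler tour of the result is a closed trail of $H$ that visits every member of $\mathcal S$. Apply Lemma 8, choosing in each $S\in\mathcal S$ the closing cycle given by Lemma 10. We obtain a cycle of $G$ with at least $\sum_Sd(S)/\kappa_1$ vertices. By (5), this is at least $|W|/(5\kappa_1)$. ∎

*Proof of Theorem 2.* Root a spanning tree, and repeatedly remove a minimal rooted subtree with at least $s$ vertices. Each has at most $\Delta s$ vertices, so we obtain at least $(n-s)/(\Delta s)\ge n/(2\Delta s)\ge3k$ disjoint connected sets. Let $W$ contain one vertex of each.

Let $A\subseteq V$. If $A$ and $V\setminus A$ each contain one of these sets, then $d(A)\ge k$. If $A$ contains none, then each set whose chosen vertex lies in $A$ has an edge of $\delta(A)$, so $d(A)\ge|W\cap A|$. The remaining case is symmetric. Thus $W$ is $k$-edge-linked, and Theorem 1 applies. ∎

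## 8 Finding a long cycle in a vertex-transitive graph

We show that a vertex-transitive graph has a long path for a simple reason, or a sparse subgraph to which Theorem 2 applies. Dichotomies of this kind appear in [4, 13]. The averaging argument in Lemma 14 comes from [3, 11].

**Definition 7** (claw). A *$\sigma$-claw* consists of a vertex $v$ and three vertices at distance exactly $\sigma$ from $v$ whose pairwise distances are at least $\sigma$.

**Lemma 13.** *Let $\sigma\ge1$ be an integer. Suppose that a connected $n$-vertex graph has no $\sigma$-claw, and that at most $s$ vertices lie at distance less than $\sigma$ from any given vertex. Then it has a path of length at least $n/(2s)-4$.*

*Proof.* Take a longest sequence $v_1,\dots,v_m$ in which all distances are at least $\sigma$ and consecutive distances equal $\sigma$. A vertex at distance exactly $\sigma$ from $\{v_1,\dots,v_m\}$ would extend the sequence or create a claw. So all vertices are closer than that, and $m\ge n/s$. We may assume that $m>8$.

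For $2\le i\le m-2$, let $P_i$ be a shortest path from $v_i$ to $v_{i+1}$. If $P_i$ meets $P_j$, then an end of one is within distance $\sigma$ of an end of the other. As there is no claw, these ends are equal or consecutive, so $|i-j|\le2$. Any path from $v_2$ to $v_{m-1}$ in $\bigcup_iP_i$ therefore has length at least $m/2-4$. ∎

**Lemma 14.** *Let $G$ be connected and vertex-transitive on $n\ge3$ vertices, let $t\ge1$ be an integer, and put $s=4^t$. Then $G$ has a path of length at least $n/(2s)-4$, or there are edge weights $x(e)\in[0,1]$ such that:*

1. *the total weight at each vertex is at most $\log n$;*
2. *$x(\delta(A))\ge1/8$ whenever $1\le|A|\le n/2$;*
3. *$x(\delta(A))\ge(4/3)^t/24$ whenever $s\le|A|\le n/2$.*

*Proof.* Starting with no edges, add edge orbits of $\mathrm{Aut}(G)$ one at a time, each containing an edge between two current components. All components have equal size, and this size at least doubles at each step. So at most $\log n$ orbits form a connected spanning subgraph $G_0$. Each orbit $O$ is regular, of some degree $d_O$. Give the edges of each chosen orbit weight $1/d_O$, and all other edges weight 0. Then (i) holds.

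Let $f(r)$ be the number of vertices at distance less than $r$ from a vertex $v$ in $G_0$. We claim that
$$f(r)\ge2|A|\quad\Longrightarrow\quad x(\delta(A))\ge|A|/(4r).\tag{6}$$
Choose one of these $f(r)$ vertices $u$ and an automorphism $g$, independently and uniformly. With probability at least $|A|/(2n)$, we have $g(v)\in A$ and $g(u)\notin A$. In that event, $g$ maps an edge of a fixed shortest $v$–$u$ path of $G_0$ into $\delta(A)$. The image of each edge is uniform in its orbit, so it lies in $\delta(A)$ with probability at most $2x(\delta(A))/n$. The union bound proves (6).

Since $f(r)\ge\min\{r,n\}$, taking $r=2|A|$ gives (ii).

Suppose that $f(3^t)<4^t$. As $f(1)=1$, some $\varrho=3^i$ with $i<t$ has $f(3\varrho)<4f(\varrho)$. A $2\varrho$-claw would give four disjoint open balls of radius $\varrho$ inside one of radius $3\varrho$, so $G_0$ has no such claw. Also $f(2\varrho)<s$, and Lemma 13 gives the path.

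Otherwise $f(3^t)\ge s$. Placing disjoint balls along a shortest path shows that $f(2i\cdot3^t)\ge\min\{n,is\}$ for every integer $i\ge1$. For $s\le|A|\le n/2$, take $i=\lceil2|A|/s\rceil\le3|A|/s$. Then (6) with $r=2i\cdot3^t$ gives (iii). ∎

*Proof of Theorem 3.* We may assume that $n$ is large. We may also assume that the degree is at least 3, since otherwise $G$ is a cycle. Put
$$q=\lceil8c_0\log n\rceil,\quad \Delta=\lceil2q\log n\rceil,\quad \lambda=\lceil\log(\Delta n)\rceil,\quad k=c\Delta^4\lambda^{13}.$$
Then $\Delta=O(\log^2n)$ and $k=O(\log^{21}n)$. Let $t$ be least with $(4/3)^t\ge48k$. Since $\log4/\log\frac43<4.82$, we have $s=4^t=O(\log^{102}n)$.

Apply Lemma 14. If it gives a path, Proposition 2 gives a cycle of length $\Omega(n/s)$.

Otherwise replace every edge $e$ by $q$ parallel copies, and keep each independently with probability $x(e)$. By Proposition 1, some outcome is connected, has maximum degree at most $\Delta$, and satisfies
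$$d(A)\ge\frac q2\cdot\frac{(4/3)^t}{24}\ge k\qquad\text{whenever }s\le|A|\le n/2.$$
By Theorem 2, it has a cycle of length at least $n/(2cs\Delta^5\lambda^{10})=\Omega(n/\log^{122}n)$. This cycle has more than two vertices, so it is a cycle of $G$. ∎

## 9 Discussion and open problems

Theorem 3 is optimal up to the power of $\log n$, which we have not tried to minimize. The Lovász conjecture itself is not resolved here. Our argument cannot reach a linear bound as it stands, because both the decomposition in Lemma 1 and the length of the routes cost logarithmic factors.

Some restriction on the degree is needed in Theorem 1. In $K_{k,m}$ with $m\ge k$, the side of size $m$ is $k$-edge-linked, while no cycle is longer than $2k$. Some lower bound on $k$ is also needed: in the cubic graphs of [6], the whole vertex set is 3-edge-linked. We do not know whether, for each fixed $\Delta$, a sufficiently large constant $k$ already forces a cycle of length $|W|/\mathrm{polylog}\,n$.

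Finally, Theorem 3 says that in a connected vertex-transitive graph, the uniform distribution on the vertices gives every longest path mass at least $1/\mathrm{polylog}\,n$. We ask whether every connected graph has a distribution with this property. This would be a fractional counterpart of the bounds on hitting sets for longest paths in [24].
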